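\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{remark}
\newtheorem{question}{Question}

\def\cA{{\mathcal A}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\vep{\varepsilon}
\def\La{\Lambda}
\def\Diff{\operatorname{Diff}}
\def\Int{\operatorname{int}}

\title{Absence of aperiodic classes away from homoclinic tangencies in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed $3$-manifold. We show that a $C^1$ generic diffeomorphism of $M$ away from homoclinic tangencies has no aperiodic class: each of its chain recurrence classes is a homoclinic class. Heterodimensional cycles are allowed, and no Lyapunov stability is assumed. This answers, in dimension three, a question of Bonatti and of Crovisier-Sambarino-Yang.

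The main step is a finiteness theorem: $C^1$ generically, a totally disconnected partially hyperbolic chain recurrence class is isolated. Its proof reduces the center dynamics to a finite family of piecewise affine interval maps.
\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian manifold and $\Diff^1(M)$ the space of its $C^1$ diffeomorphisms. By Bonatti-Crovisier \cite{BC}, a chain recurrence class of a generic $f\in\Diff^1(M)$ either is the homoclinic class of a periodic orbit or has no periodic point. In the second case it is called an {\em aperiodic class}. Bonatti-D\'iaz \cite{BD} proved that aperiodic classes occur locally generically as soon as $\dim M\geq3$. Their examples come from homoclinic tangencies. One says that $f$ is {\em away from homoclinic tangencies} if no diffeomorphism $C^1$ close to $f$ has a hyperbolic periodic orbit with a non-transverse homoclinic intersection.

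\begin{question}[\cite{Bo,CSY}]\label{q}
For a generic diffeomorphism away from homoclinic tangencies, is every chain recurrence class a homoclinic class?
\end{question}

On surfaces the answer is positive, by Pujals-Sambarino \cite{PS}. In higher dimensions, Crovisier \cite{Cr10,Cr11} and Crovisier-Sambarino-Yang \cite{CSY} showed that an aperiodic class would be partially hyperbolic, with a one-dimensional center along which all Lyapunov exponents vanish. J.~Yang \cite{Ya} excluded the Lyapunov stable ones. For Lyapunov stable classes of singular flows, periodic orbits were found by Gan-Yang-Zheng \cite{GYZ}, who recall Question \ref{q} as an open problem for vector fields, and by Gan-Xi-Yang-Zheng \cite{GXYZ} through a study of codimension one partially hyperbolic dynamics. These results do not reach classes of saddle type.

\subsection{Aperiodic classes in dimension three}

From now on $\dim M=3$.

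\begin{theorem}\label{thm.main}
For a $C^1$ generic diffeomorphism of $M$ away from homoclinic tangencies, every chain recurrence class is a homoclinic class.
\end{theorem}

\begin{corollary}
A $C^1$ generic diffeomorphism of $M$ with uncountably many chain recurrence classes is a $C^1$ limit of diffeomorphisms with a homoclinic tangency.
\end{corollary}

Heterodimensional cycles are not excluded, so Theorem \ref{thm.main} applies to open sets of non-hyperbolic systems.

\subsection{Totally disconnected partially hyperbolic classes}

We call a compact invariant set {\em partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into three line bundles, with $E^s$ contracting and $E^u$ expanding. A class is {\em isolated} if it is open in the chain recurrent set. The next two results make no assumption on tangencies.

\begin{theorem}\label{thm.isolated}
For a generic $f\in\Diff^1(M)$, every totally disconnected partially hyperbolic chain recurrence class is an isolated homoclinic class.
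\end{theorem}

\begin{theorem}\label{thm.ph}
For a generic $f\in\Diff^1(M)$, every partially hyperbolic chain recurrence class contains a periodic orbit.
\end{theorem}

An aperiodic class has no continuation, so destroying one class by a perturbation proves nothing. One must also prevent new classes from appearing, in particular next to homoclinic classes. We proceed in three steps.
\begin{enumerate}
\item After a perturbation, the center dynamics near a totally disconnected class is given by finitely many interval maps.
\item We make these maps piecewise affine. A periodic orbit which expands the center then has an unstable interval of definite size, however weak the expansion, unless that interval meets a break point. A finite induction with the connecting lemma turns this into the isolation of homoclinic classes.
\item The remaining classes are neutral along the center. Near them we round the interval maps to a lattice, and the dynamics becomes hyperbolic.
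\end{enumerate}

Piecewise affine approximation goes back to Jakobson \cite{Ja}. The use of break points in Step 2 imitates Singer's use of critical points \cite{Si}, and Lemma \ref{lem.dichotomy} is an argument of Denjoy-Sacksteder type \cite{Sa}. As in \cite{GXYZ}, each perturbation has to keep a prescribed part of the dynamics untouched. The use of strong stable connections in Section \ref{sect.homoclinic} follows Crovisier-Pujals \cite{CP}. Related finiteness theorems, for attractors, are due to Kleptsyn-Volk \cite{KV} and Crovisier-Potrie-Sambarino \cite{CPS}.

\begin{remark}
Bonatti \cite{Bo} conjectures more, namely that there are only finitely many classes away from tangencies. We do not prove this: homoclinic classes containing non-trivial continua are not shown to be isolated. We also do not treat higher dimensions. Sections \ref{sect.disconnected} and \ref{sect.model} use that $E^s$ and $E^u$ are one-dimensional.
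\end{remark}

Section \ref{sect.prelim} collects preliminaries. Section \ref{sect.disconnected} reduces the problem to totally disconnected classes. Step 1 is carried out in Section \ref{sect.model} and the induction of Step 2 in Section \ref{sect.covered}. The theorems are proved in Section \ref{sect.proofs}.

\section{Preliminaries}\label{sect.prelim}

A periodic orbit in a partially hyperbolic set is called {\em contracting} or {\em expanding} according to the sign of its center exponent. Strong leaves are denoted by $W^{ss}$ and $W^{uu}$. We extend the three bundles to a neighborhood of the set and fix thin cone fields around them. The difference of two close points is taken in a chart.

\subsection{Generic properties and the connecting lemma}

The following properties hold for generic $f\in\Diff^1(M)$.
\begin{enumerate}[(G1)]
\item Periodic orbits are hyperbolic, and every chain transitive compact set is a Hausdorff limit of periodic orbits. A class containing a periodic orbit is its homoclinic class. Periodic orbits of the same index in one class are homoclinically related. (\cite{BC,Cr06})
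\item If a class is isolated, then for $g$ close to $f$ the maximal invariant set of $g$ in a small fixed neighborhood of the class is chain transitive. (\cite{BC})
\item A non-hyperbolic homoclinic class contains periodic orbits with a Lyapunov exponent arbitrarily close to $0$. (\cite{Wa})
\item If $f$ is away from homoclinic tangencies, its aperiodic classes are partially hyperbolic in the above sense. (\cite{CSY})
\end{enumerate}
An ergodic hyperbolic measure whose stable-unstable splitting is dominated is supported on a homoclinic class \cite[Section 1]{Cr11}. So on a partially hyperbolic aperiodic class every invariant measure has center exponent $0$.

We use Hayashi's connecting lemma in the following form.

\begin{lemma}[\cite{Ha,BC,Cr06}]\label{lem.connecting}
Let $g_*\in\Diff^1(M)$, let $y$ be a non-periodic point and let $\vep>0$. There is $N$ such that each small neighborhood $B$ of $y$ contains a neighborhood $B'$ of $y$ with the following property. Put $T=\bigcup_{i=0}^Ng_*^i(B)$. Let $g$ be a homeomorphism equal to $g_*$ on $T$, and suppose that $x,x'\notin T$ are joined to $B'$ by a forward and a backward orbit segment of $g$, respectively. Then there is a diffeomorphism $h$, supported in $T$ and $\vep$-close to the identity in the $C^1$ topology, such that a forward orbit segment of $h\circ g$ joins $x$ to $x'$. This segment lies in the union of $T$ and the two given segments.
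\end{lemma}

In the references $g$ is a diffeomorphism. The perturbation boxes of \cite[Th\'eor\`eme 2.1]{BC} depend only on $g|_T$, so no regularity is needed elsewhere.

\subsection{Blocks and covered points}

An open set $U$ is a {\em block} for $f$ if $\La_f=\bigcap_{n\in\mathbb Z}f^n(\overline U)$ is contained in $U$, is partially hyperbolic, and is the maximal invariant set between two levels of a filtration. An orbit whose $\alpha$- and $\omega$-limit sets lie in $\La_f$ is then contained in $\La_f$, and a fine pseudo-orbit with both ends in $\La_f$ stays close to $\La_f$. Blocks persist under perturbation. Every partially hyperbolic class lies in arbitrarily small blocks.

Some intermediate maps will only be piecewise $C^1$. A homeomorphism $g$ is an {\em $\vep$-perturbation} of $f$ if $g\circ f^{-1}$ is $\vep$-close to the identity in the Lipschitz topology. For small $\vep$ the cone conditions persist and the graph transform applies \cite{HPS}. Points whose forward orbit stays in $\overline U$ have Lipschitz strong stable curves. An expanding periodic orbit $q\subset\La_f$ has a continuation, still denoted by $q$, and $W^u(q)$ is a Lipschitz surface transverse to the stable cone along orbits that stay in $U$. These objects vary continuously with $g$ in the $C^0$ topology.

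\begin{definition}
A point $x$ whose forward orbit stays in $\overline U$ is {\em covered by $q$} if $W^{ss}(x)\cap W^u(q)\neq\emptyset$.
\end{definition}

The orbit of an intersection point lies in $\La_g$, so the intersection is transverse. Hence:
\begin{enumerate}[(C1)]
\item Being covered is invariant under $g$ and along strong stable leaves. It is an open condition on $(g,x)$, for the $C^0$ topology on $\vep$-perturbations.
\item Let $q'\subset\La_g$ be another expanding periodic orbit, near which $g$ is $C^1$. Then (C1) holds for $q'$ among maps equal to $g$ near $q'$. If $q'$ is covered by $q$, then so is every point covered by $q'$, by the inclination lemma.
\end{enumerate}

\section{Continua in aperiodic classes}\label{sect.disconnected}

\begin{proposition}\label{prop.disconnected}
For generic $f$, a partially hyperbolic aperiodic class is totally disconnected.
\end{proposition}

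We need two known results. Two distinct close points form a {\em center pair} if their difference lies in the center cone.

\begin{theorem}[{\cite{Cr11}}]\label{thm.types}
For generic $f$, let $K$ be a partially hyperbolic chain transitive compact subset of an aperiodic class. If $K$ contains arbitrarily close center pairs, then there are continuous families $(\gamma_x)_{x\in K}$ of arbitrarily short open center curves, with $x\in\gamma_x$ and $f(\overline{\gamma_x})\subset\gamma_{f(x)}$.
\end{theorem}

In the language of \cite{Cr11}, the hypothesis implies that $K$ is not twisted. Every type of central dynamics other than the neutral one then puts $K$ in a homoclinic class.

\begin{theorem}[\cite{CPS}]\label{thm.cps}
For generic $f$, let $K$ be a partially hyperbolic set which is a union of strong unstable leaves. If $x\neq y$ are close points of $K$ in the same local strong stable leaf, then there are points $x'\in W^{uu}_{loc}(x)$, arbitrarily close to $x$, with $W^{ss}_{loc}(x')\cap W^{uu}_{loc}(y)=\emptyset$.
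\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop.disconnected}]
Suppose that the class $C$ contains a non-trivial continuum. Fix a small $\delta>0$ and take subcontinua whose diameters tend to $0$. Either one of them has all forward iterates of diameter at most $\delta$, or we stop each just before its diameter exceeds $\delta$ and take a Hausdorff limit. Replacing $f$ by $f^{-1}$ if necessary, we get a non-trivial continuum $\Gamma\subset C$ whose backward iterates have diameter at most $\delta$.

By domination, two points $x,y\in\Gamma$ either lie in one strong unstable leaf, or their far backward iterates form center pairs. In the second case we write $x<y$ or $y<x$, according to an orientation of $E^c$ transported backward from $\Gamma$. This is a total order on the leaves meeting $\Gamma$.

{\em Case 1: $\Gamma$ meets two leaves.} Take coordinates $(s,c,u)$ along the three bundles. For close $x,y$, the projections of $W^{uu}_{loc}(x)$ and $W^{ss}_{loc}(y)$ to the $(s,u)$-plane cross once. Let $\Delta(x,y)$ be the height of the first curve minus that of the second over the crossing. This function is continuous, and its sign is preserved by iteration. So on $\Gamma$,
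\[x<y\iff\Delta(x,y)<0\iff\Delta(y,x)>0.\]
Since $\Gamma$ is connected, it contains points $x<z<y$. By (G1) there is a periodic point $p$ very close to $z$, with orbit close to $C$. Both $\Delta(p,\cdot)$ and $\Delta(\cdot,p)$ change sign on $\Gamma$, so both vanish somewhere on $\Gamma$. Then $p\in C$, a contradiction.

{\em Case 2: $\Gamma$ is a strong unstable arc.} Iterating it forward, we see that $C$ contains a whole leaf. Let $K\subset C$ be minimal among the nonempty compact invariant unions of strong unstable leaves. It is transitive.

We claim that $K$ contains arbitrarily close center pairs. Suppose not. Given $x\in K$ and another local leaf of $K$ passing very near $x$, let $y$ be the point of that leaf with $y-x\in E^s\oplus E^c$. Then $y-x$ is in the stable cone, for otherwise a bounded number of iterations would produce a center pair. The same applies to $f(x)$ and the image leaf, and so on. So the distance from $f^n(x)$ to the image leaf contracts within the stable cone, and $W^{ss}_{loc}(x)$ meets the leaf. Since there are no compact leaves, $K$ has distinct local leaves arbitrarily close to each other. This contradicts Theorem \ref{thm.cps} and proves the claim.

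The trapped curves of Theorem \ref{thm.types} extend to orbits close to $K$. Take a periodic orbit very close to $K$. Its center curve is mapped into itself by the return map. The local strong stable leaves through this curve fill a disc of uniform size, each point of which converges to a periodic orbit. A leaf of $K$ crosses the disc, so $K$ contains a periodic orbit, again a contradiction.
\end{proof}

\section{Reduction to interval maps}\label{sect.model}

\subsection{Admissible pairs}

Let $C$ be a totally disconnected partially hyperbolic class of $f_*$. Choose a metric in which the bundles are almost orthogonal and partial hyperbolicity is seen after one iterate. Let $\lambda<1$ be a domination rate and $A$ a bound for $\|Df^{\pm1}\|$, both valid near $f_*$. Put
\[\alpha=\frac{|\log\lambda|}{200\log A}\leq\frac1{100}.\]
The class has a block $U$ which is a finite union of open sets $U_i$ with disjoint closures and arbitrarily small diameters. If these diameters and the neighborhood $\cO$ of $f_*$ are small, there are numbers $u_i,s_i>0$ such that for $f\in\cO$, near $\overline{U_i}$,
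\begin{itemize}
\item $\|Df\|\leq e^{(1+\alpha/2)u_i}$, and $Df$ expands a thin unstable cone by at least $e^{(1-\alpha/2)u_i}$;
\item $\|Df^{-1}\|\leq e^{(1+\alpha/2)s_i}$, and $Df^{-1}$ expands a thin stable cone by at least $e^{(1-\alpha/2)s_i}$.
\end{itemize}
We call $(\cO,U)$ an {\em admissible pair}. Countably many admissible pairs suffice to treat all $(f_*,C)$. Smaller blocks inside $U$ inherit these properties.

\subsection{Interval systems}

An {\em interval system} is a finite family $G=(G_e)$ of bi-Lipschitz embeddings $G_e:D_e\to\mathbb R$, where each $D_e$ is a finite union of compact intervals. A {\em path} is a finite or infinite sequence of {\em edges} $e_k$ and {\em values} $c_k\in D_{e_k}$ with $c_{k+1}=G_{e_k}(c_k)$.

\begin{proposition}\label{prop.model}
Let $(\cO,U)$ be admissible and let $f\in\cO$ be $C^2$. Fix any continuous norm on $E^c$. There are a diffeomorphism $f_0$, arbitrarily $C^1$ close to $f$ and equal to $f$ outside $U$, a $C^1$ interval system $F$, compact sets $K_e\subset\Int D_e$, disjoint compact sets $V_e\subset U$ with union $V$, and a $C^1$ submersion $c$ from a neighborhood of $V\cup f_0(V)$ to $\mathbb R$, with the following properties. Each piecewise $C^1$ system $G$ on the same intervals, close enough to $F$, has a {\em lift} $\hat G$, and $\hat F=f_0$.
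\begin{enumerate}[\rm(H1)]
\item On $V_e$ one has $c\in D_e$ and $c\circ\hat G=G_e\circ c$. The homeomorphism $\hat G$ depends continuously on $G$, in the $C^0$ and in the Lipschitz topology. It is $C^1$ except over the break points of $G$.
\item The level sets of $c$ are almost tangent to $E^s\oplus E^u$, and $|F_e'\circ c|$ is arbitrarily close to $\|Df|_{E^c}\|$ in the given norm.
\item The {\em core} $\bigcup_e V_e\cap c^{-1}(K_e)$ is a neighborhood of $\La_{f_0}$.
\item Each forward infinite or bi-infinite path of $G$ is realized by an orbit $x_k\in V_{e_k}$ of $\hat G$ with $c(x_k)=c_k$. If $c_k\in\Int D_{e_k}$, then $x_k\in\Int V$. Two forward orbits with the same path lie in the same strong stable leaves. Two orbits with the same edges and close values on a long time interval $[-n,n]$ are close at time $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix neighborhoods $U'\Subset U''\Subset U$ of $\La_f$, and a smooth $\chi:M\to[0,1]$, supported in $U$ and equal to $1$ near $\overline{U''}$. Let $r\to0$. Constants below do not depend on $r$.

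{\em Step 1: cylinders.} Suppose that $f^k(x)\in U_{i_k}$ for a long interval of times around $0$. Let $n$ and $m$ be the first integers for which $u_{i_0}+\dots+u_{i_{n-1}}$ and $s_{i_0}+\dots+s_{i_{-m+1}}$ exceed $|\log r|$. Call $a=(i_{-m},\dots,i_n)$ the word of $x$. The sets $W_a$ of points with word $a$ are open and disjoint.

If the difference of two points of $W_a$ is outside the center cone, it grows at one of the strong rates until one end of the word. So its length is at most $r^{1-\alpha}$. Hence $W_a$ lies within $Cr^{1-\alpha}$ of a smooth curve $\gamma_a$ tangent to a slightly wider center cone.

{\em Step 2: center coordinates.} Let $j=\lfloor|\log r|/(20\log A)\rfloor$. Push a smooth line field in the unstable cone forward by $f^j$, and one in the stable cone by $f^{-j}$. We get line fields $E^u_j,E^s_j$ on the $r^{1/2}$-neighborhood of $\bigcup W_a$. Since $f$ is $C^2$, their derivatives are at most $CA^{3j}\leq r^{-1/4}$. They are $Df$-invariant up to an angle $C\lambda^j\leq Cr^{10\alpha}$. Put $P=E^s_j\oplus E^u_j$.

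Let $\omega$ be the continuous $1$-form, defined up to sign, which vanishes on $E^s\oplus E^u$ and gives the chosen norm on $E^c$. Parametrize $\gamma_a$ by $\int\omega$. Near $W_a$, the discs of radius $r^{1-3\alpha}$ in $\exp_{\gamma_a(t)}P$ foliate a tube. Define $c_a=t$ on the disc through $\gamma_a(t)$. Then $dc_a=\omega+o(1)$. We translate the parameters so that different $c_a$ have disjoint ranges, and put $c=c_a$ on $W_a$.

An edge is a pair $e=(a,b)$ with $W_e=W_a\cap f^{-1}(W_b)$ nonempty. Put $F_e=c_b\circ f\circ\gamma_a$ and $\varphi_e=F_e\circ c_a-c_b\circ f$. This function vanishes on $\gamma_a$, and its derivative along the discs is $O(r^{10\alpha})$. Also $f^*\omega$ is a continuous multiple of $\omega$, up to $o(1)$. Therefore, within distance $r^{1-2\alpha}$ of $W_e$,
\begin{equation}\label{eq.phi}
|\varphi_e|\leq r^{1+7\alpha},\qquad \|D\varphi_e\|=o(1).
\end{equation}

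{\em Step 3: the perturbation.} On $W_e$ let $\chi_e$ be the product of the functions $\chi\circ f^k$ over the times covered by the two words. It has compact support in $W_e$, and $\|D\chi_e\|\leq r^{-1-\alpha}$. Fix a smooth line field close to $E^c$. For $x\in W_e$, let $f_0(x)$ be the point on the integral curve through $f(x)$ at which
\[c_b=c_b(f(x))+\chi_e(x)\varphi_e(x).\]
Put $f_0=f$ elsewhere. By \eqref{eq.phi}, $f_0\to f$ in the $C^1$ topology.

Let $W_e'$ and $W_e''$ be the sets of points of $W_e$ whose iterates at the times of the two words lie in $\overline{U'}$ and in $U''$, respectively. Keep the edges with $W_e'\neq\emptyset$. Put $K_e=c(W_e')$, choose $D_e$ with $K_e\subset\Int D_e$ and $D_e\subset c(W_e'')$, and put $V_e=\{\chi_e=1\}\cap c^{-1}(D_e)$. To define $\hat G$, extend $G_e-F_e$ beyond $D_e$ with a cut-off and replace $F_e$ by $G_e$ in $\varphi_e$. We require $|G_e-F_e|\leq r^2$. This gives (H1) and (H2).

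{\em Step 4: orbits and paths.} Along a word, in either time direction, errors are amplified by at most $r^{-1-\alpha}$. So:
\begin{itemize}
\item[$(*)$] over the length of a word, a pseudo-orbit of $f$ with jumps $O(r^{1+7\alpha})$ stays $o(1)$-close to the $f$-orbit of its point at time $0$.
\end{itemize}
Since $\La_{f_0}$ is close to $\La_f$, this gives (H3).

Given a path, choose $z_k\in W''_{e_k}$ with $c(z_k)=c_k$, and let $\Pi_k$ be the level disc through $z_k$. Apply the formula for $\hat G$ with $\chi_{e_k}$ replaced by $1$. It maps the part of $\Pi_k$ within $r^{1-2\alpha}$ of $z_k$ into $\Pi_{k+1}$, uniformly hyperbolically, and it sends $z_k$ within $Cr^{1-\alpha}$ of $z_{k+1}$. The shadowing lemma gives an orbit $x_k\in\Pi_k$ of this sequence of maps, within $Cr^{1-\alpha}$ of $(z_k)$. For a path starting at time $0$, we take $x_0$ on the segment of $\Pi_0$ through $z_0$ in the direction closest to $E^u_j(z_0)$. This segment is $O(r^{1+7\alpha})$-close to a curve whose backward iterates along the word stay in the unstable cone. So the past of $x_0$ follows that of $z_0$ along the word.

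By $(*)$, $x_k\in W_{e_k}$ and $\chi_{e_k}=1$ near $x_k$. So $(x_k)$ is an orbit of $\hat G$. The rest of (H4) follows from the hyperbolicity of the maps between the discs.
\end{proof}

\begin{remark}\label{rmk.lift}
The construction of Step 3 also lifts a single diffeomorphism $\phi$ of $\mathbb R$. Let $Y\subset\Int V$ be compact and $|\phi'-1|\leq\theta$. If $\phi$ is $C^0$ close enough to the identity, there is a diffeomorphism $h$, supported in a given neighborhood of $Y$ and $C_0\theta$-close to the identity in the $C^1$ topology, with $c\circ h=\phi\circ c$ near $Y$. The constant $C_0$ depends only on the angles between the bundles, and not on the norm chosen on $E^c$.
\end{remark}

\section{The points that are not covered}\label{sect.covered}

Let $(\cO,U)$ be admissible. For an expanding periodic orbit $q\subset\La_g$, let $B(q,g)$ be the set of points of $\La_g$ which are chain attainable from $q$ and are not covered by $q$. It is compact and invariant.

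\begin{theorem}\label{thm.covered}
For generic $f\in\cO$ and every expanding periodic orbit $q\subset\La_f$, the bundle $E^c$ is uniformly contracting over $B(q,f)$.
\end{theorem}

By (C1), $B(q,g)$ is upper semi-continuous in $g$. So the conclusion is an open condition for each continuation of a periodic orbit, and it suffices to prove that it is dense. We fix $f_0$ as in Proposition \ref{prop.model}, an expanding orbit $q$ of $f_0$, and an arbitrarily small $\vep>0$.

\subsection{States}

Let $G$ be an interval system and $S$ a finite union of compact intervals. Denote by $\cA=\cA(G,S)$ the smallest set which contains $\Int S$ and satisfies $G_e(\cA\cap\Int D_e)\subset\cA$ for all $e$. It is open. We say that a set of values is {\em covered} for $g$ if every point with value in this set and with forward $g$-orbit in $V$ is covered by $q$.

\begin{definition}
A {\em state} consists of a piecewise affine system $G$, a diffeomorphism $h$ and a set $S$ as above, such that with $g=h\circ\hat G$:
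\begin{enumerate}[\rm(S1)]
\item $\sup|G_e'/F_e'-1|<\vep$, and $h$ is $\vep$-close to the identity in the $C^1$ topology. Both perturbations are so small in the $C^0$ topology that Proposition \ref{prop.model} applies, that $g$ is a $C\vep$-perturbation of $f_0$, and that $\La_g$ lies in the interior of the core.
\item $c(q)\subset\Int S$, $S\subset\cA$, and $h$ is supported in $V\cap c^{-1}(S)$.
\item $S$ is covered for $g$.
\end{enumerate}
A break point of some $G_e$ is {\em good} if it lies in $\Int S$, and {\em bad} otherwise.
\end{definition}

States exist. Take a fine piecewise affine interpolation $G$ of $F$, take $h=\mathrm{id}$, and let $S$ consist of small intervals around the values of $q$. A forward path starting in $S$ extends backward along the edges of $q$. By (H4), the extended path is realized in $W^u(q)$. This gives (S3).

\begin{lemma}\label{lem.A-covered}
In a state, $\cA$ is covered.
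\end{lemma}
\begin{proof}
Let $z$ have its forward orbit in $V$ and $c(z)\in\cA$. If the orbit takes a value in $S$, then $z$ is covered. Otherwise it is an orbit of $\hat G$. Choose a finite path from $S$ to $c(z)$ whose only value in $S$ is the first one, and continue it by the path of $z$. By (H4) and (S2), the result is realized by an orbit of $g$. This orbit is covered by (S3), and it passes through $W^{ss}(z)$.
\end{proof}

Consequently we may add to $S$ any finite union of compact intervals in $\cA$. By (C1) and compactness, a state remains a state when $G$ is changed slightly in the $C^0$ topology, subject to (S1). In particular we can make the absolute values of the slopes of $G$ multiplicatively independent without moving the break points. Then
\begin{equation}\label{eq.slopes}
\text{no nonempty composition of affine pieces of $G$ has slope $\pm1$.}
\end{equation}

\begin{lemma}\label{lem.break}
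If a bad break point lies in $\overline\cA$, there is a state with fewer bad break points.
\end{lemma}
\begin{proof}
Let $\xi$ be such a break point of $G_e$. If $\xi\in\cA$, enlarge $S$. Otherwise take a path from $\Int S$ to a point of $\cA$ very close to $\xi$, and let $Y\subset\cA$ be its finite set of values. Let $a^-<\xi<a^+$ be the nearest points among $Y$, the other break points of $G_e$, and $\partial D_e$. Replace $G_e$ on $[a^-,a^+]$ by its chord.

One of $a^\pm$ is very close to $\xi$. So the change is $C^0$ small and preserves (S1). The chosen path is unchanged, so $Y$ lies in the new set $\cA$, and we add a neighborhood of $Y$ to $S$. The break point $\xi$ has disappeared, and the new ones are good.
\end{proof}

\subsection{The boundary of $\cA$}

Assume now that \eqref{eq.slopes} holds and that no bad break point lies in $\overline\cA$. Then there is $\rho>0$ such that $G_e$ is defined and affine on the $\rho$-neighborhood of each point of $K_e\cap\partial\cA$. Let $\Omega$ be the compact, shift-invariant space of bi-infinite paths with $c_k\in K_{e_k}\cap\partial\cA$ for all $k$. For a bi-infinite path $z$, put
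\[\ell_k(z)=\prod_{i=1}^k|G'_{e_{-i}}(c_{-i})|^{-1}.\]
We say that $\Omega$ is {\em contracting} if $\ell_k\geq2$ on $\Omega$ for some $k$.

\begin{lemma}\label{lem.dichotomy}
Suppose that $\Omega$ is not contracting. For each $d>0$ there are $y\in\Omega$ and an expanding periodic path $q'$ such that:
\begin{enumerate}[\rm(a)]
\item $\ell_k(q')\leq1$ for all $k\geq0$;
\item over the period that ends at time $0$, $q'$ has the same edges as a segment of a path in $\Omega$ and $d$-close values, and $|c_0(q')-c_0(y)|<d$;
\item either $y=q'$, or $y$ is not periodic and for each $n$ there is a forward path which has the edges of $y$ and $1/n$-close values during $[-n,n]$, and eventually coincides with $q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Omega$ contains an expanding periodic path, shift it so that (a) holds and take $y=q'$. Assume that it contains none. There is an ergodic measure $\mu$ on $\Omega$ with $\int\log|G'|\,d\mu\geq0$. Its support contains a path $z$ with $\ell_k:=\ell_k(z)\leq1$ for all $k$, since otherwise the support would be uniformly contracting. Write $z_{-k}$ for the backward shifts of $z$.

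We claim that $\ell_k\to0$. If not, choose $k_1<k_2<\cdots$ such that $\ell_{k_i}\to\limsup\ell_k>0$, the signs of the corresponding derivatives agree, and $z_{-k_i}$ converges to a path with value $\bar c$ at time $0$. Let $\Phi_i$ be the composition along $z$ from time $-k_{i+1}$ to time $-k_i$. For large $i$ its partial compositions have slopes at most $2$ in absolute value. So $\Phi_i$ is affine on $I=(\bar c-\rho/4,\bar c+\rho/4)$, converges to the identity, and maps $\cA\cap I$ into $\cA$.

Suppose that $\bar c$ is not isolated in $\partial\cA$. Then $I$ contains two components of $\cA$ with disjoint closures. For large $i$, $\Phi_i$ maps each of them into itself. So $\Phi_i$ has two fixed points, against \eqref{eq.slopes}. Thus $\bar c$ is isolated in $\partial\cA$. The set $\{c_0=\bar c\}$ is then open in $\Omega$ and has positive $\mu$-measure. By Kac's formula, some first return to this set has slope at least $1$ in absolute value. By \eqref{eq.slopes}, repeating this return gives an expanding periodic path in $\Omega$. This contradiction proves the claim.

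We can now choose $k_1<k_2<\cdots$ such that $\ell_k\leq\ell_{k_i}$ for all $k\geq k_i$, such that $\ell_{k_{i+1}}/\ell_{k_i}\to0$, and such that $z_{-k_i}$ converges to some $y\in\Omega$. We have $\ell_k(y)\leq1$ for all $k$. So $y$ is not periodic, by \eqref{eq.slopes} and our assumption. For large $i$, the inverse composition $\Psi_i$ from time $-k_i$ to time $-k_{i+1}$ is affine on the $\rho/2$-neighborhood of $c_0(y)$, and it converges there to the constant $c_0(y)$. Fix a large $i_0$. The fixed point of $\Psi_{i_0}$ defines a periodic path $q'$ satisfying (a) and (b).

The value $\Psi_i(c_0(q'))$ tends to $c_0(y)$. It is sent to $c_0(q')$ by edges which converge to the future edges of $y$. Extending this path backward along $y$ for $n$ steps gives (c).
\end{proof}

\subsection{Enlarging the covered set}

Let $R>0$ be such that $S$ contains the $2R$-neighborhood of each good break point, and $\Int D_e$ contains the $2R$-neighborhood of $K_e$.

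\begin{lemma}\label{lem.link}
Assume that \eqref{eq.slopes} holds, that no bad break point lies in $\overline\cA$, and that $\Omega$ is not contracting. Then there is a state $(G,h',S')$ with $S'\supset S$ such that either a bad break point has become good, or $S'$ contains the $R/2$-neighborhood of a point outside $S$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem.dichotomy} with $d$ much smaller than $R$ and $\rho$. Add to $S$ small intervals around the values of $q'$, and let $\cA'$ be the resulting open set. By (a) and (b), the $\rho/2$-neighborhood of $c_0(q')$ can be pulled back along $q'$ forever, and it shrinks to $q'$. This has two consequences. First, $c_0(y)$ and all later values of $y$ lie in $\cA'$. Second, since $c_0(y)\notin\cA$, neither $q'$ nor the paths in (c) take a value in $\cA$. These paths and $y$ are therefore realized by orbits of $g$. We use the same letters $q'$ and $y$ for the realizations.

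Pull back along $q'$ the interval of radius $t$ around $c_0(q')$, and let $t$ grow from $0$ to $R$. As long as no break point is met, the pull-backs are affine and have radius at most $t$, by (a). By (b) they stay in the sets $\Int D_e$ and avoid the good break points. So either $\cA'$ contains the interval of radius $R$, or it contains a bad break point. Choose $S'\subset\cA'$ which contains $S$ and the intervals just added, a neighborhood of that bad point or the $R/2$-neighborhood of $c_0(y)$, and neighborhoods of $c_0(y),\dots,c_N(y)$. The integer $N$ will be that of Lemma \ref{lem.connecting}.

As in Lemma \ref{lem.A-covered}, each point with value in $S'$ and forward orbit in $V$ is covered by $q$ or by $q'$. This fact and (S3) persist under $C^0$ small perturbations supported away from $q'$. By (C2), it remains to make $q'$ covered by $q$ with such a perturbation.

There are orbits of $g$ in $V$ which start with a value in $S$ and pass arbitrarily close to $y$. Indeed, $c_{-n}(y)\in\overline\cA$. Take a path from $S$ to a value very close to $c_{-n}(y)$, follow the edges of $y$ for $2n$ steps, and discard what precedes the last value in $S$. The shadowing argument for (H4) realizes this finite path, using the word of its last edge to fix the end. The realization is close to $y$ at time $0$.

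Suppose that $y\neq q'$. By (c) and (H4), $y$ is also accumulated by points of $W^s(q')$ whose forward orbits lie in $V$. Put $y_*=y$. If $y=q'$, the orbits just constructed accumulate on a point $y_*\in W^s_{loc}(q')\setminus q'$, as close to $q'$ as we wish. Its forward orbit has the same values as $q'$.

In both cases $y_*$ is not periodic, and near its forward orbit $g$ agrees with a diffeomorphism, obtained by smoothing the break points. Apply Lemma \ref{lem.connecting} at $y_*$, with $T$ so small that it is disjoint from $q'$ and contained in $V\cap c^{-1}(S'\setminus S)$. We get $h_1$ such that an orbit of $h_1\circ g$ starts with a value in $S$, stays in $V$ and converges to $q'$. By (S3) this orbit is covered by $q$. Since $W^s(q')=W^{ss}(q')$, so is $q'$. The supports of $h$ and $h_1$ are disjoint, so $h'=h_1\circ h$ satisfies (S1).
\end{proof}

\subsection{Proof of Theorem \ref{thm.covered}}

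Starting from any state, repeat the following: arrange \eqref{eq.slopes}, then apply Lemma \ref{lem.break} if possible, and otherwise Lemma \ref{lem.link} if possible. The number of bad break points never increases. While it stays constant, the same $R$ can be used, and the points given by Lemma \ref{lem.link} are $R/2$-separated in a bounded set. So the process stops. We reach a state in which $\Omega$ is contracting and $\partial\cA$ contains no break point.

We claim that every point of $\La_g$ which is chain attainable from $q$ has its value in $\overline\cA$. Suppose not, and fix a small $\delta>0$. Take finer and finer pseudo-orbits from $q$ to such a point. They lie in the core. Stop each at the first time its value is at distance at least $\delta$ from $\overline\cA$. In the limit we get a backward orbit in the core whose values satisfy
\[d(c_0,\overline\cA)\geq\delta,\qquad d(c_{-k},\overline\cA)\leq\delta\quad(k\geq1).\]
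None of these values lies in $\overline\cA$, by forward invariance and (S2). So they form a path which stays $\delta$-close to $\partial\cA$. For small $\delta$ this path contracts exponentially, because $\Omega$ does. Follow it from the point of $\overline\cA$ nearest to $c_{-k}$. For large $k$ we find $d(c_0,\overline\cA)<\delta$, a contradiction.

By the claim and Lemma \ref{lem.A-covered}, each orbit in $B(q,g)$ has its path in $\Omega$. Near $B(q,g)$ the map $g$ equals $\hat G$ and is $C^1$. By (H1) and (H2), it contracts $E^c$ uniformly there. Finally, smooth $G$ in tiny neighborhoods of its break points. This gives a diffeomorphism $g_*$ which is $C\vep$-close to $f_0$ in the $C^1$ topology, arbitrarily $C^0$ close to $g$, and equal to $g$ on a fixed neighborhood of $B(q,g)$. By upper semi-continuity, $E^c$ is uniformly contracting over $B(q,g_*)$. \qed

\section{Finiteness of chain recurrence classes in a block}\label{sect.proofs}

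Throughout this section $(\cO,U)$ is an admissible pair.

\subsection{Homoclinic classes are isolated}\label{sect.homoclinic}

\begin{proposition}\label{prop.mixed}
For generic $f\in\cO$, a homoclinic class $H\subset U$ which contains a contracting periodic orbit $p$ and an expanding one $q$ is isolated.
\end{proposition}
\begin{proof}
Otherwise, by (G1), there are periodic orbits $P_n$ outside $H$ which converge to a compact set $K\subset H$. The set $K$ is not hyperbolic. If it were, the local invariant manifolds of $P_n$ would meet those of points of $K$, and $P_n$ would lie in $H$. By Theorem \ref{thm.covered}, some point of $K$ is covered by $q$. So $P_n$ is chain attainable from $q$ for large $n$. The same argument for $f^{-1}$ shows that $p$ is chain attainable from $P_n$. Hence $P_n\subset H$, a contradiction.
\end{proof}

\begin{proposition}\label{prop.one-index}
For generic $f\in\cO$, a homoclinic class $H\subset U$ whose periodic orbits all have the same index is hyperbolic, hence isolated.
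\end{proposition}

\begin{proof}
We may assume that $H=H(p)$ with $p$ contracting. Suppose that $H$ is not hyperbolic. A generic $f$ is not on the boundary of a given open set. So $f$ has a neighborhood $\cU_0$ in which the chain recurrence class of $p$ is never hyperbolic and never contains an expanding periodic orbit robustly. By (G1) and (G3), $p$ is homoclinically related to orbits with center exponent arbitrarily close to $0$.

{\em Step 1: no strong connections.} Fix such an orbit $Q_0$, with exponent small compared with $\cU_0$. Let $\cU$ be a much smaller neighborhood of $f$, in which $Q_0$ remains related to $p$. We claim:
\begin{itemize}
\item[$(**)$] if $g\in\cU$ and $P,P'$ are homoclinically related to $p$, then $W^u(P)\cap W^{ss}(P')$ contains no non-periodic point.
\end{itemize}
We recall the argument, which is that of \cite{CP}. Let $x$ be such a point. There are periodic orbits $P_n$ related to $p$ which converge to a heteroclinic cycle between $P'$ and $Q_0$ avoiding $x$, and which spend most of their period near $Q_0$. A small perturbation at $x$ makes $W^u(P)$ meet $W^{ss}(P_n)$. Next multiply the center derivative along $P_n$ by a factor close to $1$, so that $P_n$ becomes expanding. This can be done in tiny balls, without changing the map on the local strong leaves of $P_n$. We obtain, inside $\cU_0$, a heterodimensional cycle of co-index one between $P$ and $P_n$. Bonatti-D\'iaz-Kiriki \cite{BDK} proved that such a cycle can be made robust by a small perturbation when one of the two homoclinic classes is non-trivial. This contradicts the choice of $\cU_0$.

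{\em Step 2: opening a gap.} Take $Q$ related to $p$, with positive center multiplier and with exponent small compared with $\cU$. By $(**)$ and the connecting lemma, $W^{ss}(Q)\cap H=Q$. So there are a block $U_1\supset H$ and a neighborhood $N$ of a fundamental domain of $W^{ss}_{loc}(Q)$ such that, for maps $C^0$ close to $f$, no full orbit in $U_1$ meets $N$.

Perturb $f$ within $\cU$, in a tiny neighborhood of $Q$. First bring the center multiplier very close to $1$, keeping $Q$ attracting along its local center curve. Then split a point of $Q$ into three hyperbolic fixed points $Q^-<q<Q^+$ of the return map $\mathcal R$. Here $q$ is expanding, and the arc $\gamma=[Q^-,Q^+]$ attracts the rest of the local center curve. We may assume that near $\gamma$ the derivative $D\mathcal R$ is $\eta$-close to a matrix $\mathrm{diag}(\lambda_s,1,\lambda_u)$, with $\eta$ as small as we wish. Let $g$ be a generic diffeomorphism very close to the resulting map. The following persists under all our perturbations: $W^u(p)$ crosses the strong stable leaves of the local center curve outside $\gamma$, and the strong unstable leaf of each point of $\gamma$ crosses $W^s(p)$.

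Thus $H_g=H(p,g)$ is chain attainable from $q$. It is not hyperbolic, so by Theorem \ref{thm.covered} it has a point covered by $q$. By (C1) there are a periodic orbit $P'\subset H_g$, different from those of $Q^\pm$, and a point $x\in W^u(q)\cap W^{ss}(P')$.

{\em Step 3: closing the gap.} Take $C^1$ coordinates $(s,t,u)$ in which $\gamma$ lies on the $t$-axis and $\{s=0\}$ is a local center-unstable manifold. Let $d(t)$ be the distance from $t\in\gamma$ to $\{Q^-,Q^+\}$, and put
\[L=\{(s,t,u):t\in\gamma,\ |(s,u)|<d(t)\}.\]
Under $\mathcal R^{-1}$, a point of $L$ with $s=0$ stays in $L$ and converges to $q$. A point with $s\neq0$ leaves $L$ with $|s|\geq d(t)/2$. Its difference with the nearer of $Q^\pm$ then grows along the stable direction, and its backward orbit meets $N$. Hence $H_g\cap L=\emptyset$, and the visits of the orbit of $x$ to $L$ form a backward half-orbit of $\mathcal R$ in $\{s=0\}$. Let $x_0$ be the last visit.

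Let $\psi$ be a bump function equal to $1$ near $0$ and supported in $[0,1/2)$. Write $\mathcal R_c=\mathcal R|_\gamma$, and compose $g$ on the left with the map which is the identity outside $L$ and is given on $L$ by
\[(s,t,u)\mapsto\Big(s,\ t+\psi\Big(\frac{|(s,u)|}{d(t)}\Big)\big(\mathcal R_c^{-1}(t)-t\big),\ u\Big).\]
Since $|\mathcal R_c^{-1}(t)-t|\leq C\eta\,d(t)$, this map is $C\eta$-close to the identity in the Lipschitz topology. It is $C^1$ except at $Q^\pm$. The new return map fixes $\gamma$ pointwise, and the forward orbit of $x_0$ is unchanged. Along the new backward orbit of $x_0$ we have $s=0$, the coordinate $u$ decays geometrically, and $t$ changes by at most $C\eta|u|$ at each step. So this orbit converges to an interior point $v$ of $\gamma$.

Fix heteroclinic orbits in $H_g$ which relate $P'$ and $p$. They avoid $L$ and tiny balls around $Q^\pm$. In these balls, make the map $C^1$, keeping $\gamma$ pointwise fixed and attracting from outside. An arbitrarily small perturbation now makes $v$ a contracting periodic point which attracts the whole local center curve. Then $v$ is homoclinically related to $p$. A last small perturbation restores the intersection of $W^u(v)$ with $W^{ss}(P')$. This contradicts $(**)$.
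\end{proof}

\subsection{Neutral blocks can be made hyperbolic}

\begin{proposition}\label{prop.rounding}
Let $f\in\cO$ and let $C\subset U$ be a totally disconnected aperiodic class. For each $\vep>0$ there is a neighborhood $U_C$ of $C$ with the following property. For every block $U_1\subset U_C$ there is a diffeomorphism $g$, which is $\vep$-close to $f$ in the $C^1$ topology, arbitrarily $C^0$ close to $f$, and arbitrarily $C^1$ close to $f$ outside $U_1$, whose chain recurrent set in $U_1$ is hyperbolic.
\end{proposition}

\begin{proof}
Let $L$ be a large integer. All center exponents on $C$ vanish. So there is a continuous norm on $E^c$ for which $|\log\|Df|_{E^c}\||<1/(10L)$ on $C$. Since $C$ is totally disconnected and has no periodic point, it has a clopen subset which meets every orbit, with return times in $[L,2L]$. We extend the norm, and take a small open neighborhood $W$ of this subset. If $U_C$ is small, both properties hold on the maximal invariant set of $U_1$, for all maps close enough to $f$, and this set is disjoint from $\partial W$.

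Apply Proposition \ref{prop.model} to a $C^2$ approximation of $f$, the block $U_1$ and this norm. The set $\La_{f_0}\cap W$ splits into finitely many compact sets $Y_w$, according to the sequence $w$ of edges followed until the first return. The sets $f_0^j(Y_w)$, $1\leq j\leq L$, are pairwise disjoint. The composition $F_w$ is defined on finitely many intervals around $c(Y_w)$, and $1/2\leq|F_w'|\leq2$.

Let $\delta$ be tiny and put $I=\delta\,(\mathbb Z+[-\frac14,\frac14])$. We claim that there are $C^1$ maps $G_w$ and a universal constant $C_1$ with $|G_w-F_w|\leq C_1\delta$ and $C_1^{-1}\leq G_w'/F_w'\leq C_1$, such that
\begin{equation}\label{eq.round}
G_w(I)\subset\Int I,\qquad |G_w'|\leq\tfrac12\ \text{on}\ I,\qquad |G_w'|\geq2\ \text{outside}\ G_w^{-1}(I).
\end{equation}
Assign to each $\delta n$ the point of $\delta\mathbb Z$ nearest to $F_w(\delta n)$. This assignment is monotone and at most three-to-one, and its consecutive values differ by at most $3\delta$. Map the component of $I$ around $\delta n$ affinely onto an interval of length $\delta/100$ within $\delta/10$ of the assigned point. Keep the images in order and at least $\delta/100$ apart. Each gap of $I$ has length $\delta/2$ and must now be mapped onto an interval of length between $\delta/100$ and $4\delta$. Do this with slopes bounded above and below, and with slope at least $2$ on the part sent outside $I$. This proves the claim.

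Put $\Phi=F_w^{-1}\circ G_w$ and $\Phi_j=(1-\frac jL)\,\mathrm{id}+\frac jL\Phi$. Let $F_{w,j}$ be the composition along the first $j$ edges of $w$. The maps
\[\phi_j=F_{w,j}\circ\Phi_j\circ\Phi_{j-1}^{-1}\circ F_{w,j}^{-1},\qquad1\leq j\leq L,\]
move points by $O(\delta)$. For small $\delta$ they satisfy $|\phi_j'-1|\leq C_2/L$, with $C_2$ universal. Lift $\phi_j$ near $f_0^j(Y_w)$ by Remark \ref{rmk.lift}, with disjoint supports, and compose $f_0$ with these lifts. The resulting $g$ is $\vep$-close to $f$ if $L$ was chosen large enough. For small $\delta$ the set $\La_g$ is close to $\La_{f_0}$, so its returns to $W$ act on the values of $c$ by the maps $G_w$.

By \eqref{eq.round}, once a fine pseudo-orbit visits $W$ with a value in $I$, it has a value in $I$ at all later visits. So the values of a chain recurrent orbit at its visits to $W$ are all in $I$ or all outside $I$. In the first case $E^c$ is uniformly contracting, and in the second it is uniformly expanding.
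\end{proof}

\subsection{Proof of Theorems \ref{thm.main}, \ref{thm.isolated} and \ref{thm.ph}}

\begin{proposition}\label{prop.finite}
For $g$ in an open and dense subset of $\cO$, the block $U$ contains only finitely many chain recurrence classes, and each of them contains a periodic orbit.
\end{proposition}
\begin{proof}
Let $f\in\cO$ be generic and let $\vep>0$. By Propositions \ref{prop.mixed} and \ref{prop.one-index}, the homoclinic classes of $f$ in $U$ are isolated. By Proposition \ref{prop.disconnected}, Proposition \ref{prop.rounding} applies to every other class $C$ in $U$. By Conley's theory and compactness, the chain recurrent set in $U$ is covered by finitely many disjoint blocks, each of which either isolates a single homoclinic class or lies in some $U_C$.

Perform the perturbation of Proposition \ref{prop.rounding} in each block of the second kind. The result $g$ is $\vep$-close to $f$ in the $C^1$ topology. It is so $C^0$ close to $f$ that the same blocks cover its chain recurrent set in $U$. In blocks of the second kind this set is hyperbolic. Near each block of the first kind, $g$ is arbitrarily $C^1$ close to $f$. By (G2), such a block contains a single class, and this class contains a periodic orbit. All of this holds for diffeomorphisms close to $g$ as well.
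\end{proof}

A generic $f$ belongs to the open and dense set of Proposition \ref{prop.finite} for each pair $(\cO,U)$ of our countable family with $f\in\cO$. So each of its totally disconnected partially hyperbolic classes is isolated and contains a periodic orbit. With (G1), this is Theorem \ref{thm.isolated}. Theorem \ref{thm.ph} follows from Theorem \ref{thm.isolated} and Proposition \ref{prop.disconnected}. Theorem \ref{thm.main} follows from Theorem \ref{thm.ph}, (G4) and (G1). The corollary follows because a generic diffeomorphism has countably many periodic orbits. \qed

\end{document}
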